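# Profinite invariance of secondary classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the secondary classes of flat bundles, taken with values in $K_{2i-1}(\bar{\mathbb Q})$, $i\ge2$, are transported by arbitrary continuous homomorphisms between profinite completions. It follows that on every complex algebraic variety, however singular, they have weight zero. For smooth varieties this gives a proof of the Bloch conjecture without harmonic maps. We also prove that the degree of a profinite map to a closed odd-dimensional hyperbolic manifold with good fundamental group is an ordinary integer, and that in dimension three it obeys the Gromov–Thurston inequality. The finite quotients of the fundamental group determine the volume and the Chern–Simons invariant of a closed hyperbolic three-manifold. Among cubulated hyperbolic manifolds of higher dimension, they determine the manifold up to finitely many possibilities.

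## 1. THE THEOREM

**1.1.** Let $\Gamma$ be a finitely generated group, let $i\ge 2$, and put $m=2i-1$. A representation $r:\Gamma\to GL_d(\mathbb C)$ has a Cheeger–Chern–Simons class $\hat c_i(r)\in H^m(\Gamma,\mathbb C/\mathbb Z)$ [7]. Its imaginary part $b_i(r)\in H^m(\Gamma,\mathbb R)$ is a nonzero multiple of the Borel volume class [12]. If $r$ is defined over $\bar{\mathbb Q}$, then $\hat c_i(r)$ modulo $\mathbb Q$ is the regulator of a finer invariant,
$$\kappa_r:H_m(\Gamma,\mathbb Q)\to H_m(GL(\bar{\mathbb Q}),\mathbb Q)\to K_m(\bar{\mathbb Q})\otimes\mathbb Q .$$
The second arrow is the projection to indecomposables.

Bloch [5] conjectured that on a smooth projective variety the resulting Chern classes are torsion. Reznikov proved this in rank two [26] and then in all ranks [27]. He later treated smooth quasi-projective varieties [28], and Iyer and Simpson [17] have treated canonical extensions across a normal crossing divisor. These proofs use a harmonic metric to kill the volume class.

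We show that there is another reason for the vanishing, and that it also applies where the classes do not vanish. Secondary classes depend only on profinite data.

Let $\Lambda$ be a second finitely generated group, and let $\Phi:\hat\Lambda\to\hat\Gamma$ be a continuous homomorphism of profinite completions. A homomorphism $f:\Gamma\to G$ to a finite group gives a homomorphism $f^\Phi:\Lambda\to\hat\Lambda\to\hat\Gamma\to G$. For a prime $\ell$, call $z\in H_m(\Lambda,\mathbb Z_\ell)$ and $w\in H_m(\Gamma,\mathbb Z_\ell)$ **$\Phi$-related** if
$$f^\Phi_*z=f_*w\quad\text{in } H_m(G,\mathbb Z/\ell^t)\quad\text{for all such } f\text{ and all } t .$$
In general $\Phi$ does not carry $\Lambda$ into $\Gamma$, so a representation of $\Gamma$ cannot be pulled back to $\Lambda$. Its secondary classes can.

**Main Theorem A.** *Let $\Lambda$ be a finitely generated group and $\mathbf G\subset GL_d$ an algebraic subgroup over $\bar{\mathbb Q}$. There is a finite set $R(\Lambda,\mathbf G)$ of representations $\Lambda\to\mathbf G(\bar{\mathbb Q})$ with the following property. For every finitely generated group $\Gamma$, every continuous $\Phi:\hat\Lambda\to\hat\Gamma$ and every $r:\Gamma\to\mathbf G(\bar{\mathbb Q})$, there is $r'\in R(\Lambda,\mathbf G)$ such that*
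$$\kappa_{r'}(z)=\kappa_r(w)\quad\text{in } K_m(\bar{\mathbb Q})\otimes\mathbb Q_\ell$$
*for all odd $m\ge3$, all primes $\ell$, and all $\Phi$-related pairs $(z,w)$ of degree $m$.*

The statement fails for $m=1$, already when $\Lambda=\Gamma=\mathbb Z$. The proof is completed in Section 4.

**1.2.** The proof uses étale Chern classes, the weights of $H^1$, and the Chebotarev theorem. The reduction of $r$ modulo a prime $\mathfrak p$ has finite image, so it can be pulled back by $\Phi$. The result lies on one of finitely many strata of the representation scheme of $\Lambda$. Étale secondary classes are constant along a stratum, so they agree modulo $\mathfrak p$ with those of one of finitely many representations in characteristic zero. If each of these candidates had a wrong class, one prime would expose all of them at once, and this is a contradiction.

Several of these ideas have a history. Reduction to finite fields and Galois symmetry were applied to primary classes of flat bundles by Grothendieck [16] and by Deligne and Sullivan [10]. The étale regulators are those of Soulé [30]. The detection of $K$-theory classes by reduction modulo primes appears in Banaszak–Gajda–Krasoń [2] and in Calegari–Garoufalidis–Zagier [6]. Liu [21] approached the volume of a three-manifold through $p$-adic regulators, which requires an open injectivity conjecture. Letting the prime $\mathfrak p$ vary avoids that difficulty.

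**1.3.** In Section 5 we take $\Phi$ to be a Galois automorphism. Write $W_\bullet$ for Deligne's weight filtration.

**Theorem B.** *Let $X$ be a connected complex algebraic variety, not necessarily smooth, irreducible or complete. Let $r:\pi_1(X)\to GL_d(\mathbb C)$ be a representation, and let $i\ge2$. Then the image of $\hat c_i(r)$ in $H^{2i-1}(X,\mathbb C/\mathbb Q)$ lies in*
$$W_0H^{2i-1}(X,\mathbb Q)\otimes\mathbb C/\mathbb Q .$$
*In particular, $\hat c_i(r)$ is torsion whenever $W_0H^{2i-1}(X,\mathbb Q)=0$.*

For smooth $X$ the group $W_0H^{2i-1}$ vanishes, and we recover the theorems of [26], [27] and [28] for algebraic varieties. On singular varieties the classes need not be torsion (5.3). Theorem B says that they are supported on the combinatorial part of the cohomology.

**1.4.** A group $\Gamma$ is **good** if $H^*(\hat\Gamma,A)\to H^*(\Gamma,A)$ is bijective for all finite modules $A$. The fundamental group of a closed hyperbolic manifold is good if it is cubulated [1], [23]. This covers all closed hyperbolic three-manifolds, and the closed arithmetic manifolds of simplest type in every dimension [4].

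Let $M$ and $N$ be closed connected oriented $n$-manifolds, with $M$ aspherical and $\pi_1(M)$ good. A continuous homomorphism $\Phi:\widehat{\pi_1(N)}\to\widehat{\pi_1(M)}$ has a degree in $\hat{\mathbb Z}$ (6.1). For tori and for hyperbolic surfaces, uncountably many degrees occur. Write $\|\cdot\|$ for simplicial volume.

**Theorem C.** *Let $M$ be a closed oriented hyperbolic manifold of odd dimension $n\ge3$ with good fundamental group. Let $N$ be any closed connected oriented $n$-manifold. Then the degree of every continuous $\Phi:\widehat{\pi_1(N)}\to\widehat{\pi_1(M)}$ belongs to $\mathbb Z$, and only finitely many degrees occur. If $n=3$, then*
$$|\deg\Phi|\cdot\|M\|\le\|N\| .$$

Finally, we prove the following.

**Theorem D.** *(i) Let $M$ and $M'$ be closed orientable hyperbolic three-manifolds whose fundamental groups have isomorphic profinite completions. Then they have the same volume and, for suitable orientations, the same Chern–Simons invariant.*

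*(ii) Let $n\ge4$. Up to isometry, only finitely many closed orientable hyperbolic $n$-manifolds with good fundamental group have a given profinite completion of $\pi_1$.*

Whether finite quotients determine hyperbolic volume is a well-known question (see [25], [21]). Liu proved the finiteness statement in dimension three [20], and the equality of volumes there under the $p$-adic conjecture just mentioned [21]. For lattices of higher rank with the congruence subgroup property, see [18].

In dimension three it is conjectured that the completion determines the manifold. We have not been able to verify the present status of this conjecture, on which X. Xu has been working. A proof would contain Theorem D(i), but would not give Theorems A, B, C or D(ii).

## 2. ÉTALE REGULATORS

**2.1.** Let $V$ be a connected noetherian scheme on which $\ell$ is invertible. Let $r:\Lambda\to GL_d(\mathcal O(V))$ be a representation of a discrete group. Grothendieck [16] defines Chern classes $c_a(r)$, of degree $2a$, in the cohomology of the complex
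$$R\mathrm{Hom}\big(C_*(\Lambda),\,R\Gamma(V_{\text{ét}},\mathbb Z/\ell^t(a))\big).$$
They are natural in $V$ and in $\Lambda$, they are compatible as $t$ varies, and they satisfy the Whitney formula.

Let $P$ be an integral polynomial in the Chern classes, homogeneous of weight $i$. Evaluating $P(r)$ on a class $z\in H_{2i-1}(\Lambda,\mathbb Z/\ell^t)$ gives an element of $H^1(V,\mathbb Z/\ell^t(i))$. Passing to the limit in $t$, we get a $\mathbb Z_\ell$-linear map
$$\varepsilon_P(r,\cdot):H_{2i-1}(\Lambda,\mathbb Z_\ell)\to H^1(V,\mathbb Z_\ell(i)).$$
The target is the continuous $H^1$ of the étale fundamental group of $V$. The construction has two properties that we use below.

(a) $\varepsilon_P$ commutes with pull-back along morphisms $V'\to V$.

(b) If $r$ factors through a homomorphism $f:\Lambda\to G$, then the $t$-th component of $\varepsilon_P(r,z)$ depends only on the given representation of $G$ and on $f_*z\in H_{2i-1}(G,\mathbb Z/\ell^t)$.

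**2.2.** For a field $F$, block sum makes $H_*(GL(F),\mathbb Q)$ a commutative and cocommutative Hopf algebra. By the Milnor–Moore theorem, $H_m(GL(F),\mathbb Q)$ is the direct sum of the Hurewicz image of $K_m(F)\otimes\mathbb Q$ and the space of decomposable classes. This decomposition defines $\kappa_r$.

Let $\nu_i=i!\,\mathrm{ch}_i$ be the Newton polynomial. It is additive for direct sums, so $\varepsilon_{\nu_i}$ vanishes on decomposable classes. On the Hurewicz image, products of Chern classes vanish. There $\varepsilon_{\nu_i}$ is therefore $\pm i$ times Soulé's Chern class $c_{i,1}$.

**Theorem** (Soulé [30]; for $\ell=2$, Dwyer–Friedlander [13]). *Let $F$ be a number field containing $\sqrt{-1}$, and let $i\ge2$. For every prime $\ell$, the map*
$$c_{i,1}:K_{2i-1}(F)\otimes\mathbb Q_\ell\to H^1(F,\mathbb Z_\ell(i))\otimes\mathbb Q$$
*is injective.*

Hence, for representations $r'$ and $r$ over such a field,
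$$\varepsilon_{\nu_i}(r',z)=\varepsilon_{\nu_i}(r,w)\quad\Longrightarrow\quad\kappa_{r'}(z)=\kappa_r(w).\tag{$*$}$$

**2.3.** We recall two facts about $\hat c_i$, for $i\ge2$, from [7].

First, $\hat c_i(r)$ is constant on each connected component of $\mathrm{Hom}(\Gamma,GL_d(\mathbb C))$. Every component contains a $\bar{\mathbb Q}$-point, and the same holds for $SL_d$. So we may always take $r$ to be defined over $\bar{\mathbb Q}$.

Second, the cross terms in the Whitney formula for flat bundles are torsion. So $\hat c_i$ is additive modulo $\mathbb Q$, and it vanishes modulo $\mathbb Q$ on decomposable classes. Thus there is a $\mathbb Q$-linear map $\mathrm{reg}:K_{2i-1}(\bar{\mathbb Q})\otimes\mathbb Q\to\mathbb C/\mathbb Q$ such that
$$\hat c_i(r)\equiv\mathrm{reg}\circ\kappa_r \pmod{\mathbb Q},\qquad b_i(r)=\mathrm{Im}\circ\mathrm{reg}\circ\kappa_r .$$

## 3. REDUCTION TO FINITE FIELDS

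In this section $F$ is a number field and $O=\mathcal O_F[1/D]$.

**3.1.** The first lemma is an arithmetic form of the rigidity recalled in 2.3.

**Lemma.** *Let $p:\mathcal V\to\mathrm{Spec}\,O$ be smooth of finite type, with geometrically connected generic fibre, and let $s$ be a section. Let $\ell\mid D$ and $i\ge2$. Then every $a\in H^1(\mathcal V,\mathbb Z_\ell(i))$ satisfies $a=p^*s^*a$.*

*Proof.* Let $V$ be the generic fibre and $\bar V$ its base change to $\bar F$. The scheme $\mathcal V$ is regular and connected. So $\pi_1(V)\to\pi_1(\mathcal V)$ is surjective, and restriction to $V$ is injective on $H^1$.

Consider the inflation–restriction sequence
$$0\to H^1(F,\mathbb Z_\ell(i))\to H^1(V,\mathbb Z_\ell(i))\to H^1(\bar V,\mathbb Z_\ell(i))^{\mathrm{Gal}(\bar F/F)} .$$
The group $H^1(\bar V,\mathbb Z_\ell)$ is torsion-free. At a prime of good reduction of norm $q$, the eigenvalues of geometric Frobenius on this group have absolute value $q^{1/2}$ or $q$. None of them equals $q^i$, so the last term of the sequence is zero.

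Thus $a|_V$ comes from $F$. The section shows that it comes from $s^*a$. $\square$

**3.2.** The second lemma detects finitely many classes by a single prime.

**Lemma.** *Let $a_j\in H^1(O,\mathbb Z_{\ell_j}(i_j))$, for $1\le j\le J$, be nonzero classes, where $\ell_j\mid D$ and $i_j\ge1$. There is a maximal ideal $\mathfrak p\subset O$ such that every $a_j$ has nonzero restriction to the residue field $k(\mathfrak p)$.*

*Proof.* Put $\Pi=\pi_1(\mathrm{Spec}\,O)$. Let $\chi_j:\Pi\to\mathbb Z_{\ell_j}^\times$ be the $i_j$-th power of the cyclotomic character, and represent $a_j$ by a continuous cocycle. If $g\in\Pi$ is a Frobenius element at $\mathfrak p$, then the restriction of $a_j$ to $k(\mathfrak p)$ is zero exactly when
$$a_j(g)\in(\chi_j(g)-1)\,\mathbb Z_{\ell_j}.\tag{1}$$
Let $H=\bigcap_j\ker\chi_j$. The quotient $\Pi/H$ is abelian, and each $a_j|_H$ is a homomorphism. There are two cases.

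Suppose first that $a_j|_H=0$. Then $a_j$ is a cocycle on $\Pi/H$. The equality $a_j(gg')=a_j(g'g)$ gives
$$(\chi_j(g')-1)\,a_j(g)=(\chi_j(g)-1)\,a_j(g').$$
Hence $a_j(g)=(\chi_j(g)-1)\,x$ for a fixed $x\in\mathbb Q_{\ell_j}$. The class $a_j$ is nonzero, so $x\notin\mathbb Z_{\ell_j}$. A Frobenius element has $\chi_j(g)\ne1$. Therefore (1) fails at every $\mathfrak p$.

Now let $J_0$ be the set of indices with $a_j|_H\ne0$. There is $h\in H$ with $a_j(h)\neq0$ for all $j\in J_0$. Indeed, suppose that $h$ works for some of these indices and that $h'$ works for one more. Since the targets are torsion-free, $hh'^{\,e}$ works for all of them, for all but finitely many integers $e$.

Since $\chi_j(h)=1$, the inequalities
$$|a_j(g)|_{\ell_j}>|\chi_j(g)-1|_{\ell_j},\qquad j\in J_0,$$
hold for all $g$ in a neighbourhood of $h$. By the Chebotarev theorem, this neighbourhood contains a Frobenius element. At the corresponding prime, (1) fails for every $j$. $\square$

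## 4. PROOF OF THE MAIN THEOREM

**4.1.** Since $\Lambda$ is finitely generated, $\mathrm{Hom}(\Lambda,\mathbf G)$ is an affine scheme of finite type over $\bar{\mathbb Q}$. Partition the underlying variety into smooth connected locally closed subvarieties $V_1,\dots,V_J$. Choose $r_j\in V_j(\bar{\mathbb Q})$, and put
$$R(\Lambda,\mathbf G)=\{r_1,\dots,r_J\}.$$

Now let $\Gamma$, $\Phi$ and $r$ be given. Fix a number field $F$ containing $\sqrt{-1}$ over which $\mathbf G$, the $V_j$, the $r_j$ and $r$ are defined. By $(*)$, Theorem A follows from a more precise, integral statement.

**Proposition.** *There is an index $j$ such that*
$$\varepsilon_P(r_j,z)=\varepsilon_P(r,w)\quad\text{in }H^1(F,\mathbb Z_\ell(i))$$
*for all $\ell$, all $i\ge2$, all $P$ of weight $i$, and all $\Phi$-related pairs $(z,w)$ of degree $2i-1$.*

**4.2.** *Proof.* Suppose not. For each $j$, choose $\ell_j$, $i_j$, $P_j$ and a $\Phi$-related pair $(z_j,w_j)$ such that
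$$a_j=\varepsilon_{P_j}(r_j,z_j)-\varepsilon_{P_j}(r,w_j)\ne0 .$$
Choose $D$ divisible by all the $\ell_j$, and so divisible that the following hold over $O=\mathcal O_F[1/D]$.

1. The group $\mathbf G$ extends to a closed subgroup scheme $\mathcal G\subset GL_{d,O}$, and $r(\Gamma)\subset\mathcal G(O)$.
2. Each $V_j$ extends to a locally closed subscheme $\mathcal V_j$ of $\mathcal H=\mathrm{Hom}(\Lambda,\mathcal G)$. It is smooth over $O$, and $r_j$ is a section of it.
3. Every point of $\mathcal H$ lies in some $\mathcal V_j$.

Condition 3 can be arranged because $\mathcal H$ is of finite type over $O$. The complement of $\bigcup\mathcal V_j$ is constructible and misses the generic fibre, so it lies over finitely many primes.

By 2.1(a), the $a_j$ now come from nonzero classes in $H^1(O,\mathbb Z_{\ell_j}(i_j))$. Choose $\mathfrak p$ as in Lemma 3.2, so that none of them vanishes on $k(\mathfrak p)$.

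**4.3.** Let $f:\Gamma\to G=\mathcal G(k(\mathfrak p))$ be the reduction of $r$. The group $G$ is finite, so $f^\Phi:\Lambda\to G$ is defined. It is a $k(\mathfrak p)$-point of $\mathcal H$, and hence of some $\mathcal V_j$. Fix this $j$.

Let $u$ be the universal representation of $\Lambda$ over $\mathcal V_j$, and apply Lemma 3.1 to the class $\varepsilon_{P_j}(u,z_j)$. Pulling back to the point $f^\Phi$ and using 2.1(a), we get
$$\varepsilon_{P_j}(f^\Phi,z_j)=\varepsilon_{P_j}(r_j,z_j)\big|_{k(\mathfrak p)} .$$
On the other hand, $z_j$ and $w_j$ have the same image in the homology of $G$ with coefficients in $\mathbb Z/\ell_j^t$, for every $t$. By 2.1(b) and 2.1(a),
$$\varepsilon_{P_j}(f^\Phi,z_j)=\varepsilon_{P_j}(f,w_j)=\varepsilon_{P_j}(r,w_j)\big|_{k(\mathfrak p)} .$$
So $a_j$ vanishes on $k(\mathfrak p)$. This contradicts the choice of $\mathfrak p$, and proves the Proposition and Theorem A. $\square$

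## 5. THE BLOCH CONJECTURE FOR SINGULAR VARIETIES

**5.1.** Let $X$ be as in Theorem B, and fix a prime $\ell$. Choose a finitely generated field $k\subset\mathbb C$ over which $X$ and a base point are defined. The space $X(\mathbb C)$ has the homotopy type of a finite complex. Put $\Gamma=\pi_1(X(\mathbb C))$.

By the comparison theorems, $\hat\Gamma$ is the étale fundamental group of $X_{\bar k}$, and $H^m(X(\mathbb C),\mathbb Z/\ell^t)$ is the étale cohomology of $X_{\bar k}$. So each $\sigma\in\mathrm{Gal}(\bar k/k)$ gives an automorphism $\Phi_\sigma$ of $\hat\Gamma$. By duality, it also acts on $H_m(X(\mathbb C),\mathbb Z_\ell)$.

For a homomorphism $f:\Gamma\to G$ to a finite group, the map $H^m(G,\mathbb Z/\ell^t)\to H^m(X,\mathbb Z/\ell^t)$ is the characteristic map of the associated étale $G$-torsor. It is therefore natural for automorphisms of the pointed scheme $X_{\bar k}$. Dually, for every $z\in H_m(X,\mathbb Z_\ell)$, the images of $z$ and $\sigma z$ in $H_m(\Gamma,\mathbb Z_\ell)$ are $\Phi_\sigma$-related.

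We use the following properties of weights [9]. The Galois group preserves $W_\bullet\otimes\mathbb Q_\ell$. It contains a Frobenius element whose eigenvalues on $\mathrm{Gr}^W_jH^m(X,\mathbb Q_\ell)$ have absolute value $q^{j/2}$, for some $q>1$. Finally, $\mathrm{Gr}^W_jH^m=0$ for $j<0$, and also for $j<m$ if $X$ is smooth. It follows that a class with finite Galois orbit lies in $W_0\otimes\mathbb Q_\ell$.

**5.2.** *Proof of Theorem B.* By 2.3 we may assume that $r$ is defined over $\bar{\mathbb Q}$. Regard $\kappa_r$ as a linear map on the homology of $X$. Apply Theorem A with $\Lambda=\Gamma$ and $\Phi=\Phi_\sigma$. For every $\sigma$ we get
$$\kappa_r\circ\sigma\in\{\kappa_{r'}:\ r'\in R(\Gamma,GL_d)\}.$$
The right-hand side is a finite set that does not depend on $\sigma$.

Let $\varphi$ be any $\mathbb Q$-linear form on $K_m(\bar{\mathbb Q})\otimes\mathbb Q$. Then the class $\varphi\circ\kappa_r\in H^m(X,\mathbb Q)$ has finite Galois orbit in $H^m(X,\mathbb Q_\ell)$. So it lies in $W_0$. Since $\varphi$ is arbitrary,
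$$\kappa_r\in W_0H^m(X,\mathbb Q)\otimes K_m(\bar{\mathbb Q}).\tag{2}$$
Applying $\mathrm{reg}$ gives the first assertion.

If $W_0H^m=0$, then $\hat c_i(r)$ takes its values in $\mathbb Q/\mathbb Z$. The group $H_m(X,\mathbb Z)$ is finitely generated, so $\hat c_i(r)$ is torsion. $\square$

**5.3. Example.** The weight zero part cannot be removed. Let $\Sigma$ be a finite connected simplicial complex. Let $X_\Sigma$ be the union of the coordinate subspaces of projective space that correspond to its simplices. The map $[x_v]\mapsto(|x_v|/\sum_{v'}|x_{v'}|)$ retracts $X_\Sigma$ onto a copy of $\Sigma$.

So every flat bundle on $\Sigma$ extends to $X_\Sigma$, and a secondary class of infinite order keeps infinite order. If $\Sigma$ is a triangulated closed hyperbolic three-manifold, we obtain a projective variety with a rank two flat bundle of nonzero volume class.

## 6. THE MILNOR INEQUALITY FOR PROFINITE MAPS

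**6.1.** Let $M$ be a closed oriented aspherical $n$-manifold with $\Gamma=\pi_1(M)$ good. Dualizing the definition of goodness gives
$$\varprojlim_G H_n(G,\mathbb Z/\ell^t)=H_n(\Gamma,\mathbb Z/\ell^t)=(\mathbb Z/\ell^t)\cdot[M],$$
where $G$ runs over the finite quotients of $\Gamma$.

Let $N$ be a closed connected oriented $n$-manifold, and let $\Phi:\widehat{\pi_1(N)}\to\hat\Gamma$ be continuous. We also write $[N]$ for the image of the fundamental class in $H_n(\pi_1(N),\mathbb Z)$. For each $\ell$ there is a unique $u_\ell\in\mathbb Z_\ell$ such that $[N]$ and $u_\ell[M]$ are $\Phi$-related. We put
$$\deg\Phi=(u_\ell)_\ell\in\hat{\mathbb Z}.$$
For a homomorphism induced by a continuous map, this is the usual degree. For an isomorphism between the completions of two such good groups, it is a unit of $\hat{\mathbb Z}$.

**6.2.** We need to see hyperbolic volume as a Borel class. The following is a variant of a computation of Goncharov [14], who uses the half-spin representations.

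**Lemma.** *Let $n=2i-1\ge3$. There are a representation $\tau:SO_0(n,1)\to GL_d(\mathbb C)$ and a constant $\gamma_n\neq0$ with the following property. For every closed oriented hyperbolic $n$-manifold $M$ with holonomy $\rho$,*
$$b_i(\tau\rho)[M]=\gamma_n\,\mathrm{vol}(M).$$

*Proof.* Let $\tau$ and $\tau^-$ be the two irreducible summands of $\bigwedge^i\mathbb C^{2i}$ under $SO(2i,\mathbb C)$. The involution $\theta$ of $SO(2i)$ given by conjugation by a reflection fixes $SO(n)$ and exchanges $\tau$ with $\tau^-$.

The class $b_i$ comes from the continuous cohomology of $GL_d(\mathbb C)$. Under the van Est isomorphism and compact duality, it corresponds to a nonzero multiple of the primitive class $x\in H^n(U(d))$ that is the suspension of $\mathrm{ch}_i$. Its pull-back to $SO_0(n,1)$ is $\gamma_n$ times the volume class, for some constant $\gamma_n$. This constant is nonzero exactly when $x$ pulls back nontrivially under the map of compact duals
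$$S^n=SO(2i)/SO(n)\to U(d),\qquad g\mapsto\tau(g)\,\tau(\theta g)^{-1}.$$

The further pull-back of $x$ to $SO(2i)$ is the suspension of $\mathrm{ch}_i(\tau)-\mathrm{ch}_i(\tau^-)$. In the standard coordinates $y_1,\dots,y_i$ on a maximal torus,
$$\mathrm{ch}(\tau)-\mathrm{ch}(\tau^-)=\pm\prod_{a=1}^i(e^{y_a}-e^{-y_a}).$$
The component of degree $i$ is $\pm2^i$ times the Euler class. The Euler class is indecomposable in $H^*(BSO(2i),\mathbb Q)$, so its suspension is nonzero. $\square$

**6.3.** *Proof of Theorem C.* By 2.3 and Lemma 6.2, there is $r:\pi_1(M)\to GL_d(\bar{\mathbb Q})$ with $b_i(r)[M]=\gamma_n\mathrm{vol}(M)$. In particular $\kappa_r[M]\ne0$. Choose a $\mathbb Q$-linear form $\varphi$ on $K_n(\bar{\mathbb Q})\otimes\mathbb Q$ with $\varphi(\kappa_r[M])=1$.

Theorem A gives a single $r'\in R(\pi_1(N),GL_d)$ such that
$$\kappa_{r'}[N]=u_\ell\cdot\kappa_r[M]\quad\text{in }K_n(\bar{\mathbb Q})\otimes\mathbb Q_\ell\quad\text{for every }\ell .$$
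Apply $\varphi$. We find that $u_\ell$ is the rational number $u=\varphi(\kappa_{r'}[N])$, which does not depend on $\ell$. This number lies in every $\mathbb Z_\ell$, so it is an integer. It depends only on $r'$, so only finitely many degrees occur. Taking regulators, we also get
$$b_i(r')[N]=\deg\Phi\cdot\gamma_n\,\mathrm{vol}(M).\tag{3}$$

Now let $n=3$. The holonomy of $M$ lifts to $SL_2(\mathbb C)$ [8]. By Weil rigidity, a lift is conjugate to a representation $r$ over $\bar{\mathbb Q}$. For representations in $SL_2(\mathbb C)$, the number $b_2(\cdot)[N]$ is a fixed nonzero multiple of the hyperbolic volume $\mathrm{Vol}(\cdot)$ of the representation.

Repeat the argument with this $r$ and with $\mathbf G=SL_2$. We obtain $r':\pi_1(N)\to SL_2(\bar{\mathbb Q})$ with
$$\mathrm{Vol}(r')=\deg\Phi\cdot\mathrm{vol}(M).\tag{4}$$
Let $v_3$ be the volume of the regular ideal tetrahedron. Reznikov's Milnor inequality [26, 5.1] states that $|\mathrm{Vol}(r')|\le v_3\|N\|$ for every representation of $\pi_1(N)$ in $PSL_2(\mathbb C)$. By the theorem of Gromov and Thurston [31], $\mathrm{vol}(M)=v_3\|M\|$. The required inequality follows. $\square$

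**6.4. Remark.** The same argument applies with any class in $H_n(\Lambda,\mathbb Z)$, for $\Lambda$ finitely generated, in place of $[N]$. If the class comes from a smooth complex variety with fundamental group $\Lambda$, then $\kappa_{r'}$ vanishes on it by (2). So its degree is zero for every $\Phi$. Thus a smooth variety cannot dominate $M$ even profinitely.

## 7. THE VOLUME AND THE CHERN–SIMONS INVARIANT OF HYPERBOLIC MANIFOLDS

**7.1.** *Proof of Theorem D(i).* Let $\Phi:\widehat{\pi_1(M')}\to\widehat{\pi_1(M)}$ be an isomorphism. Its degree is both an integer and a unit of $\hat{\mathbb Z}$, so it is $\pm1$. Orient $M'$ so that the degree is $1$. Theorem C, applied to $\Phi$ and to $\Phi^{-1}$, gives $\|M\|=\|M'\|$. Hence $\mathrm{vol}(M)=\mathrm{vol}(M')$.

Let $r$ be the lifted holonomy of $M$, as in 6.3. Let $F$ and $r'=r_j$ be given by Proposition 4.1 for $\mathbf G=SL_2$. By (4), $\mathrm{Vol}(r')=\mathrm{vol}(M')$. A representation of a closed hyperbolic three-manifold group that attains the volume of the manifold is discrete and faithful [11, Theorem 6.1]. By Mostow rigidity, $r'$ is conjugate to a lift of the holonomy of $M'$.

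Consider the class
$$\delta=r'_*[M']-r_*[M]\in H_3(SL(F),\mathbb Z).$$
The space $BSL(F)^+$ is simply connected, so $\delta$ is the Hurewicz image of some $\tilde\delta\in K_3(F)$. Proposition 4.1, with $P=c_2$, gives $c_{2,1}(\tilde\delta)=0$ in $H^1(F,\mathbb Z_\ell(2))$ for every $\ell$.

The field $F$ is totally imaginary, so its Milnor $K_3$ vanishes [3]. Hence $K_3(F)=K_3^{\mathrm{ind}}(F)$, and this group is finitely generated. By the theorem of Levine [19] and Merkurjev–Suslin [22], $c_{2,1}$ is injective on $K_3^{\mathrm{ind}}(F)\otimes\mathbb Z_\ell$ for every $\ell$. So $\tilde\delta=0$, and therefore
$$\hat c_2(r')[M']=\hat c_2(r)[M]\quad\text{in }\mathbb C/\mathbb Z .$$
For a lift of the holonomy, this number determines the complex volume $\mathrm{vol}+\sqrt{-1}\,\mathrm{CS}$, with $\mathrm{CS}$ taken as usual modulo $\pi^2$ (see [24]). So the Chern–Simons invariants agree. $\square$

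**7.2. Corollary.** *Two orientable hyperbolic three-manifolds of finite volume whose fundamental groups have isomorphic profinite completions have the same volume. Two closed orientable three-manifolds with this property have the same simplicial volume.*

*Proof.* By goodness, the completion distinguishes closed hyperbolic manifolds from cusped ones. The closed case is Theorem D(i).

Let $M$ and $M'$ be cusped. Xu [34] shows that there is a homeomorphism between their boundary tori for which corresponding Dehn fillings have isomorphic profinite completions. Let the slopes tend to infinity on every cusp. Then both fillings are hyperbolic, and their volumes tend to $\mathrm{vol}(M)$ and $\mathrm{vol}(M')$ [31]. These volumes agree by Theorem D(i), so the limits agree.

For general closed manifolds, Wilton and Zalesskii [33] show that the prime summands and the JSJ pieces correspond. Corresponding pieces have isomorphic completions, and hyperbolic pieces correspond to hyperbolic pieces. The simplicial volume is the sum of the volumes of the hyperbolic pieces, divided by $v_3$ [15], [29]. $\square$

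**7.3.** *Proof of Theorem D(ii).* Fix a closed oriented hyperbolic $n$-manifold $N$ with good fundamental group. Let $M$ be another one, and let $\Phi:\widehat{\pi_1(N)}\to\widehat{\pi_1(M)}$ be an isomorphism. By Wang's theorem [32], for $n\ge4$ there are only finitely many closed hyperbolic $n$-manifolds of bounded volume. So it suffices to bound $\mathrm{vol}(M)$ in terms of $N$.

Suppose that $n$ is even. Goodness shows that $M$ and $N$ have the same Betti numbers modulo $2$, and hence the same Euler characteristic. By the Gauss–Bonnet theorem, they have the same volume.

Suppose that $n$ is odd. Then $\deg\Phi=\pm1$, as in 7.1. By (3),
$$\mathrm{vol}(M)=|\gamma_n|^{-1}\,\big|\,b_i(r')[N]\,\big|\qquad\text{for some }r'\in R(\pi_1(N),GL_d).$$
The integer $d$ depends only on $n$. So the finite set $R(\pi_1(N),GL_d)$ does not depend on $M$ or on $\Phi$. Thus $\mathrm{vol}(M)$ takes only finitely many values. $\square$

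**7.4. Remark.** For odd $n\ge5$ we do not prove that the two volumes are equal. Theorem A provides a representation in the complex group $SO(n+1,\mathbb C)$, whereas the sharp Milnor inequality concerns the real form $SO(n,1)$. In dimension three this difficulty disappears, because $SO_0(3,1)$ is itself a complex group.
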